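\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{thmX}{Theorem}
\renewcommand{\thethmX}{\Alph{thmX}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\setlist[enumerate,1]{label={\upshape(\roman*)},itemsep=0.4em,leftmargin=*}

\newcommand{\LL}{\mathbf{L}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\D}{\mathbf{D}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\KGL}{\mathrm{KGL}}
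\newcommand{\MU}{\mathrm{MU}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\vb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Maps}{Maps}
\DeclareMathOperator{\Ind}{Ind}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Algebraic versus complex cobordism of classifying stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the algebraic and complex cobordism rings of the classifying stack of an arbitrary complex linear algebraic group agree away from the locus of formal group laws of height at least two. That is, the kernel and cokernel of the comparison map are killed by a nonzero integer and, $p$-locally, by a power of $v_1$. This form of Yagita's conjecture is sharp, since it fails in height two at every odd prime. With the same error term, we extend the comparison to varieties with finitely many orbits, and we prove finite generation over Chern classes and a K\"unneth formula.
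\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setlength{\parindent}{0em}
\parskip 0.6em

\section*{Introduction}

Let $G$ be a complex linear algebraic group. The algebraic Borel construction approximates the classifying stack $BG$ by smooth varieties $U_\nu/G$, and one sets $\Omega^*(BG)=\varprojlim_\nu\Omega^*(U_\nu/G)$, degree by degree. This is the coefficient ring of $G$-equivariant algebraic cobordism \cite{Des,Kri1,HML}. Khan and Ravi \cite{KR} showed that the same limit, formed in spectra, computes the cohomology of the stack $BG$ with coefficients in any motivic spectrum. Passing to complex points, one obtains ring homomorphisms
\begin{equation}\label{eq:comp}
\MGL^{2*,*}(BG)\twoheadrightarrow\Omega^*(BG)\to\MU^*(BG).
\end{equation}

A guiding question of the subject is how much of the algebraic theory is topological. In K-theory all of it is, as both sides give the completed representation ring \cite[Thm.~3.1]{Tot1}. Totaro found that the Chow ring of $BG$ agrees with $\MU^*(BG)\otimes_{\MU^*}\Z$ in all the examples he computed. Yagita then conjectured that $\Omega^*(BG)\to\MU^*(BG)$ is bijective for every $G$ (see \cite{Yag,Tot2}). This was verified for particular groups, such as finite abelian groups and most classical groups \cite{Yag,Des}.

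In this paper we give an answer that is valid for all groups. Let $\LL$ be the Lazard ring. For a prime number $p$, the prime ideal
\[ \fs_p=(p,v_1)=(p,[\PP^{p-1}])\subseteq\LL \]
cuts out the formal group laws of height $\ge2$ in characteristic $p$. We call an ideal \emph{supersingular} if it is a finite product of ideals $\fs_p$, repetitions allowed. An $\LL$-module is \emph{negligible} if it is killed by a supersingular ideal. Equivalently, for some $N\ge1$ it is killed by $N$, and its $p$-primary part is killed by $[\PP^{p-1}]^N$ for every $p$.

\begin{thmX}\label{thmX:main}
For every complex linear algebraic group $G$, both maps in \eqref{eq:comp} have negligible kernel and cokernel. In particular, $\MU^{\odd}(BG)$ is negligible. The torsion subgroups of all three rings are negligible as well.
\end{thmX}

The closest general results are due to Krishna, who proved the comparison with rational coefficients \cite{Kri1} and with the torsion index inverted \cite{Kri2}. There the coefficients are changed \emph{before} passing to the limit, which for a finite group leaves only the cobordism of a point. Theorem~\ref{thmX:main} concerns the integral rings. For instance $\Omega^*(B\mu_p)=\LL[\![x]\!]/[p](x)$ is torsion-free, so that no nonzero submodule of it is negligible.

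One consequence is that $\Omega^*(BG)\otimes\Q\simeq\MU^*(BG)\otimes\Q$, with the tensor product formed \emph{after} the limit. The right-hand side is computed from abelian subgroups by the theorems of Hopkins--Kuhn--Ravenel \cite[Thm.~A]{HKR} and Fausk \cite[Thm.~1.2]{Fau}. Another is that the $\varprojlim^1$ term left undetermined in \cite[\S 8]{KR} is negligible in the case of $BG$.

The error term cannot be confined to a smaller locus. Totaro already suspected that Kriz's odd Morava K-theory classes \cite{Krz} should obstruct an unconditional comparison \cite[Introduction]{Tot1}. We deduce the following complement from the calculation of Kriz and Lee \cite{KL}.

\begin{thmX}\label{thmX:sharp}
Let $p$ be an odd prime, $P$ a Sylow $p$-subgroup of $\GL_4(\mathbf{F}_p)$, and $G=P\times P\times P$. Then the localization of $\MU^{\odd}(BG)$ at $\fs_p$ is nonzero.
\end{thmX}

Thus for a prime ideal $\fp\subseteq\LL$ of residue characteristic different from $2$, the map $\Omega^*(BG)_\fp\to\MU^*(BG)_\fp$ is bijective for all $G$ \emph{if and only if} the formal group law at $\fp$ has height at most one.\footnote{The obstruction in Theorem~\ref{thmX:sharp} lies in odd degrees, and we make no claim about even degrees in height $\ge2$. Nor do our results decide Totaro's conjecture on Chow rings, because the additive law has infinite height modulo $p$.}

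The comparison extends to many of the varieties of geometric representation theory. Say that a $G$-variety is \emph{paved} if it has a finite filtration by closed $G$-stable subvarieties whose strata are equivariant vector bundles over orbits. This includes every variety with finitely many orbits, such as a nilpotent cone or a spherical variety, and also the Steinberg variety.

\begin{thmX}\label{thmX:paved}
Let $X$ be a possibly singular quasi-projective complex variety with linearized $G$-action. If $X$ is paved, then the comparison map of Borel-type equivariant Borel--Moore theories
\[ \MGL^{\mathrm{BM},G}_{2*,*}(X)\to\MU^{\mathrm{BM},G}_*(X) \]
has negligible kernel and cokernel.
\end{thmX}

Totaro also raised the questions of finite generation, of the K\"unneth formula, and of independence of the base field for the Chow ring of $BG$. He showed in \cite{Tot3} that the last two properties can fail. In cobordism, all three hold up to negligible modules.

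\begin{thmX}\label{thmX:fin}
Let $k$ be an algebraically closed field of characteristic zero and $G\subseteq\GL_n$ a closed subgroup. Set $\Lambda=\Omega^*(B\GL_n)=\LL[\![c_1,\dots,c_n]\!]$. There is a supersingular ideal $J$ with the following properties.
\begin{enumerate}
\item The submodule $J\cdot\Omega^*(BG)$ is contained in a finitely generated $\Lambda$-submodule of $\Omega^*(BG)$.
\item For every smooth $\GL_n$-variety $W$, the ideal $J$ kills the kernel and cokernel of
\[ \MGL^{2*,*}(BG)\otimes_\Lambda\MGL^{2*,*}([W/\GL_n])\to\MGL^{2*,*}([W/G]). \]
\item For every field extension $k'/k$, the ideal $J$ kills the kernel and cokernel of $\MGL^{2*,*}(BG)\to\MGL^{2*,*}(BG_{k'})$.
\end{enumerate}
\end{thmX}

Theorems~\ref{thmX:main}, \ref{thmX:paved} and \ref{thmX:fin} come from a single vanishing theorem (Theorem~\ref{thm:vanish}). Here is a special case.

\begin{thmX}\label{thmX:vanish}
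For $k$ and $G$ as in Theorem~\ref{thmX:fin}, there is a supersingular ideal $J$ with the following property. Let $E$ be any $\MGL$-module such that $E^{a,b}(BA)=0$ for all diagonalizable groups $A$ and all $a<2b$. Then $J\cdot E^{a,b}(BG)=0$ for all $a<2b$.
\end{thmX}

The proof studies the action of the diagonal torus $T$ on $\GL_n/G$, a device that goes back to Quillen and Duflot \cite{Qui,Duf}. The fixed locus of any subgroup $A\subseteq T$ is a union of homogeneous spaces. As in Merkurjev's work \cite{Mer}, its K-theory is computed by a Koszul complex, and we observe that a complex of length $\dim(T/A)$ suffices. This is exactly the length that an induction on $A$ can absorb. The idea that the height one part of an oriented theory is governed by the K-theory of centralizers is borrowed from Stapleton's character maps for the Morava E-theory of finite groups \cite{Sta}.

It is essential that $E$ be arbitrary, which is what the formalism of \cite{KR} permits. We apply the theorem to truncations of the fibre of the Betti realization map, and we obtain uniform exponents, in the absence of any noetherian property, by applying it to infinite products.

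\subsection*{Contents}
Sect.~\ref{sec:mot} sets up torus-equivariant cohomology theories. Sect.~\ref{sec:diag} treats diagonalizable groups, and Sect.~\ref{sec:k} contains the K-theoretic estimate for fixed loci. The vanishing theorem is proven in Sect.~\ref{sec:vanish}. We apply it to complex cobordism in Sect.~\ref{sec:mu} (proving Theorems~\ref{thmX:main} and \ref{thmX:paved}) and to finiteness questions in Sect.~\ref{sec:fin} (proving Theorem~\ref{thmX:fin}). Sect.~\ref{sec:two}, which is independent of the others, contains the proof of Theorem~\ref{thmX:sharp}.

\subsection*{Conventions}
We work over an algebraically closed field $k$ of characteristic zero. Varieties are reduced, separated and of finite type, and need not be connected. Power series are understood in the graded sense.

For a stack $\cX$, we write $\D(\cX)$ for the lisse extension of the $\infty$-category of $\MGL$-modules. It admits the six operations, and satisfies homotopy invariance, purity, the Thom isomorphism and the projective bundle formula (see \cite[\S\S 4, 6]{KR} and \cite{Kha}). We write $\vb{b}=(b)[2b]$ for the Thom twist and $\Maps$ for mapping spectra. We use the following two results.
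\begin{enumerate}[label=(F\arabic*)]
\item\label{F:conn} For a smooth variety $S$ over a field of characteristic zero, $\MGL^{a,b}(S)=0$ for $a>2b$ \cite[Thm.~B.1]{BKWX}. If $S$ is quasi-projective then $\MGL^{2*,*}(S)\simeq\Omega^*(S)$, and for the field itself this ring is $\LL$ \cite{Lev,LM}.
\item\label{F:borel} For a smooth $G$-variety $W$ and a motivic spectrum $E$, one has $R\Gamma([W/G],E)\simeq\varprojlim_\nu R\Gamma(W\times^GU_\nu,E)$ \cite[\S\S 2--3]{KR}. For $G\subseteq\GL_n$ we may take $U_\nu$ to be the variety of injective linear maps $k^n\to k^\nu$. For $G=\Gm^n$ we may also take $U_\nu=(\A^\nu\smallsetminus0)^n$.
\end{enumerate}

\subsection*{Notation}
We index cohomology by Chow degree. For a motivic spectrum $E$ and a smooth stack $\cX$, we set
\[ E_s(\cX):=\bigoplus_{b\in\Z}E^{2b-s,b}(\cX). \]
For $E\in\D(k)$ this is a graded $\LL$-module. We suppress shifts of its internal grading.

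A prime ideal $\fp\subseteq\LL$ is \emph{ordinary} if it contains no $\fs_p$. This means that its residue field has characteristic zero or carries a formal group law of height one. Negligible modules are closed under submodules, quotients and extensions.

\section{Torus-equivariant theories}\label{sec:mot}

Let $T=\Gm^n$ be the diagonal torus of $\GL_n$. By \ref{F:borel} and the projective bundle formula,
\[ E_s(BT)=E_s(k)[\![x_1,\dots,x_n]\!] \]
for every $E\in\D(k)$. We set $R=\MGL_0(BT)=\LL[\![x_1,\dots,x_n]\!]$ and write $e(\chi)\in R$ for the first Chern class of a character $\chi$.

If $W$ is a smooth $\GL_n$-variety, then $[W/T]$ is an iterated affine bundle over the full flag bundle on $[W/\GL_n]$. Hence $R$ is free over $\Lambda$ on a finite basis containing $1$, and
\begin{equation}\label{eq:flag}
E_s([W/T])\simeq R\otimes_\Lambda E_s([W/\GL_n]).
\end{equation}
Taking $W=\GL_n/G$, we see that $E_s(BG)$ is a direct summand of $E_s([W/T])$.

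\subsection{Theories}
For a smooth $T$-variety $Y$, let $M(Y)=f_!f^!(\un)\in\D(BT)$, where $f:[Y/T]\to BT$ is the projection. Then $M(Y\times Y')\simeq M(Y)\otimes M(Y')$. There are Mayer--Vietoris triangles for $T$-stable open covers, and there are Gysin triangles
\[ M(Y\smallsetminus Z)\to M(Y)\to M(Z)\vb{c} \]
for smooth closed $T$-stable subvarieties $Z$ of codimension $c$. Let $\cC\subseteq\D(BT)$ be the thick subcategory generated by the objects $M(Y)\vb{b}$. It is essentially small and closed under tensor products.

\begin{defn}
A \emph{theory} is an object $h$ of $\Ind(\cC)$, that is, an exact functor from $\cC^{\mathrm{op}}$ to spectra. For a smooth $T$-variety $Y$ we consider the graded $R$-module
\[ h_s(Y):=\bigoplus_{b\in\Z}\pi_s\Maps(M(Y),h\vb{b}). \]
\end{defn}

Every $E\in\D(k)$ defines a theory $h=\Maps(-,E|_{BT})$ with $h_s(Y)=E_s([Y/T])$. For $E=\MGL$ this is the unit $\un$ of $\Ind(\cC)$. We pass to $\Ind(\cC)$ so that the objects $M(Y)$ become compact, which will matter in Sect.~\ref{sec:fin}.

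Let $\mathbf{G}_\chi$ denote $\Gm$ with $T$ acting through $\chi$. The Gysin triangle for $0\in\A^1$ gives exact sequences
\begin{equation}\label{eq:gysin}
h_{s+1}(Y\times\mathbf{G}_\chi)\to h_s(Y)\xrightarrow{e(\chi)}h_s(Y)\to h_s(Y\times\mathbf{G}_\chi)\to h_{s-1}(Y).
\end{equation}

We need the following form of the concentration theorem (compare \cite{Tho2}). For a closed subgroup $A\subseteq T$, let $\Sigma_A\subseteq R$ be the multiplicative set generated by the classes $e(\chi)$ with $\chi|_A\ne1$.

\begin{lem}\label{lem:conc}
For every theory $h$ and smooth $T$-variety $Y$, the Gysin map $\Sigma_A^{-1}h_s(Y^A)\to\Sigma_A^{-1}h_s(Y)$ is bijective.
\end{lem}
\begin{proof}
The fixed locus is smooth, so it suffices to show that $\Sigma_A^{-1}h_*(Y\smallsetminus Y^A)=0$. By \cite{Sum}, $Y$ is covered by $T$-stable affine opens. In such an open, the ideal of the fixed locus is generated by the $T$-eigenfunctions whose weights are nontrivial on $A$. Thus $Y\smallsetminus Y^A$ is a finite union of $T$-stable opens, each of which maps equivariantly to some $\mathbf{G}_\chi$ with $\chi|_A\ne1$. The line bundle $\chi$ is equivariantly trivial on such an open. Hence $e(\chi)$ acts by zero on the motive of every $T$-stable open contained in it. We conclude by Mayer--Vietoris.
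\end{proof}

\subsection{Connectivity}
In each of $\D(k)$ and $\Ind(\cC)$, the objects $\un\vb{b}$, $b\in\Z$, generate under colimits and extensions the connective part of a t-structure \cite[Prop.~1.4.4.11]{Lur}. These are cellular variants of the Chow t-structure of \cite{BKWX}. An object $E\in\D(k)$ is $m$-coconnective if and only if $E_s(k)=0$ for $s>m$. Likewise, a theory $h$ is $m$-coconnective if and only if $h_s(\pt)=0$ for $s>m$.

\begin{lem}\label{lem:conn}
Let $Y$ be a smooth $T$-variety and $s<0$.
\begin{enumerate}
\item If $E\in\D(k)_{\ge0}$, then $E_s([Y/T])=0$. Moreover, $E_s(BG)=0$ for every linear algebraic group $G$.
\item If $h\in\Ind(\cC)_{\ge0}$, then $h_s(Y)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i) we argue as in \cite[\S 8]{KR}. Motives of smooth varieties are compact in $\D(k)$, so \ref{F:conn} implies that $E_s(S)=0$ for all smooth varieties $S$ and all $s<0$. The same holds with supports in a closed subset, by purity applied to a smooth stratification. Hence restriction to an open subset is surjective on $E_0$.

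Let $Y_\nu=Y\times^T(\A^\nu\smallsetminus0)^n$, which is a smooth variety. The map $Y_\nu\to Y_{\nu+1}$ is the zero section of a vector bundle followed by an open immersion. The tower $\{E_0(Y_\nu)\}_\nu$ therefore has surjective transition maps. The first claim now follows from \ref{F:borel} and the Milnor sequence, and the second follows from \eqref{eq:flag}.

By (i), claim (ii) holds for $h=\un\vb{b}$. It persists under colimits and extensions because $M(Y)$ is compact in $\Ind(\cC)$.
\end{proof}

In particular, for every $E\in\D(k)$ and every $G$, including the trivial group, we have
\begin{equation}\label{eq:trunc}
E_s(BG)\simeq(\tau_{\le0}E)_s(BG)\qquad\text{for }s\le0.
\end{equation}

\section{Diagonalizable groups}\label{sec:diag}

For a prime $p$, let $v_t\in\LL$ be the coefficient of $x^{p^t}$ in the $p$-series $[p](x)$, so that $v_0=p$, and let $I_t=(v_0,\dots,v_{t-1})$. A graded $\LL$-module $Q$ is \emph{Landweber exact} if $v_t$ acts injectively on $Q/I_tQ$ for all $p$ and all $t\ge0$. Free modules, including zero, are Landweber exact. The following is a motivic version of a computation of Landweber \cite{Lan1}.

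\begin{prop}\label{prop:diag}
Let $E\in\D(k)$ be such that every $E_s(k)$ is Landweber exact, and let $A\subseteq T$ be a closed subgroup. Then every $E_s(BA)$ is a Landweber exact quotient of $E_s(BT)$. In particular it is torsion-free, and it vanishes if $E_s(k)=0$.
\end{prop}

\begin{lem}\label{lem:land}
Let $Q$ be Landweber exact and $m\ge1$. Then $Q[\![x]\!]$ is Landweber exact, and $[m](x)$ acts injectively on it with Landweber exact cokernel.
\end{lem}
\begin{proof}
Since $I_t$ is finitely generated, $Q[\![x]\!]/I_t=(Q/I_t)[\![x]\!]$. This gives the first claim. For $t=0$, the lowest coefficient of $[m](x)$ is $m$. For $t\ge1$, its lowest coefficient modulo $I_t$ is a power of $v_t$ times an integer prime to $p$. In either case $[m](x)$ acts injectively on $(Q/I_t)[\![x]\!]$. Now apply the snake lemma to its action on
\[ 0\to(Q/I_t)[\![x]\!]\xrightarrow{v_t}(Q/I_t)[\![x]\!]\to(Q/I_{t+1})[\![x]\!]\to0. \qedhere\]
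\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:diag}]
Choose coordinates $t_i$ on $T$ in which $A$ is the common kernel of the characters $\chi_i=t_i^{m_i}$, where $1\le i\le r$ and $m_i\ge1$. Then $T/A=\prod_i\mathbf{G}_{\chi_i}$ and $e(\chi_i)=[m_i](x_i)$. Lemma~\ref{lem:land}, applied one variable at a time, shows that these classes form a regular sequence on each $E_s(k)[\![x_1,\dots,x_n]\!]$, with Landweber exact quotient. By \eqref{eq:gysin}, this quotient is $E_s([(T/A)/T])=E_s(BA)$.
\end{proof}

\section{K-theory of fixed loci}\label{sec:k}

In this section $\K^H$ denotes genuine $H$-equivariant algebraic K-theory. For smooth varieties it agrees with the K-theory of equivariant coherent sheaves. We use localization, homotopy invariance and the projective bundle formula from \cite{Tho1}.

\begin{defn}
A smooth $T$-variety $Z$ is \emph{K-split} if $\K_0^T(Z)$ is a free abelian group and the product map
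\[ \K^T_0(Z)\otimes\K_*(S)\to\K^T_*(Z\times S) \]
is bijective for every smooth variety $S$ with trivial action.
\end{defn}

We will prove the following two statements. The second is the only place where the height of the formal group law intervenes.

\begin{prop}\label{prop:homog}
Let $G\subseteq\GL_n$ be a closed subgroup and $Y=\GL_n/G$. Then $Y^A$ is K-split for every closed subgroup $A\subseteq T$.
\end{prop}

\begin{prop}\label{prop:amp}
Let $Z$ be a K-split $T$-variety on which the closed subgroup $A\subseteq T$ acts trivially. Let $E\in\D(k)$ satisfy $E_s(k)=0$ for $s>0$. Then the nonequivariant cohomology of $Z$ satisfies
\[ E_s(Z)_\fp=0\qquad\text{for }s>\dim(T/A) \]
at every ordinary prime $\fp$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:homog}]
The centralizer $C$ of $A$ in $\GL_n$ is a product of general linear groups with maximal torus $T$. For $y\in Y^A(k)$, the orbit map $\GL_n\to Y$ is smooth, and it is $A$-equivariant for the conjugation action on the source. Taking $A$-invariants of its differential, we find that $\operatorname{Lie}(C)$ surjects onto the tangent space of $Y^A$ at $y$. Hence all $C$-orbits in $Y^A$ are open, and $Y^A$ is a finite disjoint union of varieties $C/H$.

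We have $\K^T_*(C/H\times S)\simeq\K^H_*(T\backslash C\times S)$. The variety $T\backslash C$ is, $H$-equivariantly, an iterated affine bundle over a product of full flag varieties. So there are finitely many equivariant line bundles, independent of $S$, which identify $\K^H_*(T\backslash C\times S)$ with a direct sum of copies of $\K^H_*(S)$.

It remains to check that $\K^H_*(S)\simeq\K^H_0(k)\otimes\K_*(S)$, where $\K_0^H(k)$ is free on the irreducible representations. Every $H$-equivariant coherent sheaf on $S$ has a finite filtration on whose graded pieces the unipotent radical acts trivially. By d\'evissage we may assume that $H$ is reductive. The claim then follows from the isotypic decomposition, since $k$ is algebraically closed.
\end{proof}

The proof of Proposition~\ref{prop:amp} requires two lemmas. For a motivic spectrum $N$, write $N^Z$ for the internal Hom from $\Sigma^\infty_+Z$ to $N$. Recall that $\Sigma^\infty_+Z$ is dualizable, as $k$ has characteristic zero \cite{Rio}.

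\begin{lem}\label{lem:kgl}
Let $Z$ and $A$ be as in Proposition~\ref{prop:amp}, and set $r=\dim(T/A)$. If $N$ is a $\KGL$-module with $N_s(k)=0$ for $s>0$, then $N_s(Z)=0$ for $s>r$.
\end{lem}
\begin{proof}
Write $T=A^0\times T_r$, where $A^0$ is the identity component of $A$ and $T_r=\Gm^r$. Since $A^0$ acts trivially, $\K^T_*(Z\times S)$ is a direct sum of copies of $\K^{T_r}_*(Z\times S)$ indexed by the characters of $A^0$. Thus $Z$ is also K-split as a $T_r$-variety. In particular, the spectrum $\K^{T_r}(Z)$ is a free $\K(k)$-module on generators of degree zero.

Let $T_j=\Gm^j\subseteq T_r$, with last coordinate $t_j$. Localization for $T_j/T_{j-1}\subseteq\A^1$ gives exact triangles
\begin{equation}\label{eq:koszul}
\K^{T_j}(Z\times S)\xrightarrow{1-t_j^{-1}}\K^{T_j}(Z\times S)\to\K^{T_{j-1}}(Z\times S),
\end{equation}
which are compatible with external products. By descending induction on $j$, we obtain:
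\begin{enumerate}[label=(\alph*)]
\item The map $\K(S)\otimes_{\K(k)}\K^{T_j}(Z)\to\K^{T_j}(Z\times S)$ is invertible for all smooth $S$.
\item If $Q$ is a $\K(k)$-module with $\pi_sQ=0$ for $s>0$, then $\pi_s(Q\otimes_{\K(k)}\K^{T_j}(Z))=0$ for $s>r-j$.
\end{enumerate}
Take $j=0$. By (a), the canonical map $\KGL\otimes_{\K(k)}\K(Z)\to\KGL^Z$ is invertible on sections over every smooth $S$. By Bott periodicity it is therefore invertible. Dualizability now gives
\[ N^Z\simeq N\otimes_\KGL\KGL^Z\simeq N\otimes_{\K(k)}\K(Z). \]
Global sections commute with colimits, so we conclude by (b) with $Q=R\Gamma(k,N)$.
\end{proof}

Let $\Gamma=\Z[\beta^{\pm1}]\otimes_\LL\MU_*\MU$, where $\LL\to\Z[\beta^{\pm1}]$ classifies $x+y-\beta xy$. We regard $\Gamma$ as an $\LL$-algebra through the right unit.

\begin{lem}\label{lem:gamma}\leavevmode
\begin{enumerate}
\item For every $F\in\D(k)$ we have $(\KGL\wedge F)_s(k)\simeq\Gamma\otimes_\LL F_s(k)$, the smash product being formed over the sphere spectrum.
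\item If $Q$ is an $\LL$-module with $\Gamma\otimes_\LL Q=0$, then $Q_\fp=0$ for every ordinary prime $\fp$.
\end{enumerate}
\end{lem}
\begin{proof}
The motivic Conner--Floyd theorem \cite{SO} identifies the bigraded homotopy of $\KGL\wedge F$ with $\Z[\beta^{\pm1}]\otimes_\LL\pi_{*,*}(\MGL\wedge F)$, for every motivic spectrum $F$. Moreover, $\MGL\wedge\MGL$ is a free $\MGL$-module on generators of Chow degree zero, and its Hopf algebroid is induced from $\MU_*\MU$ \cite[\S 6]{NSO}. Hence $\pi_{*,*}(\MGL\wedge F)\simeq\MU_*\MU\otimes_\LL\pi_{*,*}F$ when $F$ is an $\MGL$-module. This proves (i).

The multiplicative law is Landweber exact, so $\Gamma$ is flat over $\LL$. A point of $\operatorname{Spec}\Gamma$ over a given formal group law consists of a unit $\beta$ and a strict isomorphism with $x+y-\beta xy$. Over an algebraic closure of the residue field of an ordinary prime $\fp$, the law is isomorphic to the multiplicative one, by Lazard's theorem or by the logarithm in characteristic zero. A suitable choice of $\beta$ makes the isomorphism strict. So there is a prime $\mathfrak{q}\subseteq\Gamma$ over $\fp$, and $\LL_\fp\to\Gamma_{\mathfrak{q}}$ is faithfully flat. This proves (ii).
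\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:amp}]
Set $N=\KGL\wedge E$. By Lemma~\ref{lem:gamma}(i), $N_s(k)=0$ for $s>0$. Since $N^Z\simeq\KGL\wedge E^Z$, the same lemma gives $N_s(Z)\simeq\Gamma\otimes_\LL E_s(Z)$. This vanishes for $s>\dim(T/A)$ by Lemma~\ref{lem:kgl}. We conclude by Lemma~\ref{lem:gamma}(ii).
\end{proof}

\section{A vanishing theorem}\label{sec:vanish}

\begin{defn}
A theory $h$ is \emph{admissible} if $h_s(T/A)=0$ for all $s>0$ and all closed subgroups $A\subseteq T$.
\end{defn}

\begin{thm}\label{thm:vanish}
Let $Y$ be a smooth $T$-variety such that $Y^A$ is K-split for every closed subgroup $A\subseteq T$. There is a supersingular ideal $J$ such that $J\cdot h_s(Y)=0$ for every admissible theory $h$ and every $s>0$.
\end{thm}

We first work at one prime at a time.

\begin{lem}\label{lem:induct}
Let $Y$ be as in Theorem~\ref{thm:vanish}, $h$ an admissible theory, and $\fp$ an ordinary prime. For every closed subgroup $A\subseteq T$, we have
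\[ h_s(Y\times T/A)_\fp=0\qquad\text{for }s>\dim(T/A). \]
\end{lem}
\begin{proof}
By noetherian induction, we may assume the claim for all closed subgroups $A'\subsetneq A$. Set $r=\dim(T/A)$, fix $s>r$, and let $Q=h_s(Y\times T/A)_\fp$. We will show that $\Sigma_A^{-1}Q=0$ and that $\Sigma_A$ acts injectively on $Q$. Together these give $Q=0$.

\emph{Step 1: $\Sigma_A^{-1}Q=0$.}
The $A$-fixed locus of $Y\times T/A$ is $Y^A\times T/A$. By Lemma~\ref{lem:conc}, it is enough to show that $h_s(Y^A\times T/A)_\fp=0$. Let $Z$ be the variety $Y^A$ with trivial $T$-action. Then $(y,t)\mapsto(t^{-1}y,t)$ is an equivariant isomorphism $Y^A\times T/A\simeq Z\times T/A$.

The functor $P\mapsto P|_{BT}\otimes M(T/A)$ takes compact objects of $\D(k)$ to $\cC$. Its Ind-extension $\D(k)\to\Ind(\cC)$ has a right adjoint. Let $E\in\D(k)$ be the value of this adjoint on $h$. Then
\[ E_i(S)\simeq h_i(S\times T/A) \]
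as $\LL$-modules, for every smooth variety $S$ with trivial action. Admissibility gives $E_i(k)=0$ for $i>0$. Proposition~\ref{prop:amp}, applied to $Y^A$, then gives $E_s(Z)_\fp=0$, as required.

\emph{Step 2: $e(\chi)$ is injective on $Q$ whenever $\chi|_A\ne1$.}
By \eqref{eq:gysin}, it suffices to show that
\begin{equation}\label{eq:obstr}
h_{s+1}(Y\times T/A\times\mathbf{G}_\chi)_\fp=0.
\end{equation}
The group $T$ acts on the torus $T/A\times\Gm$ through a homomorphism with kernel $A'=A\cap\ker\chi\subsetneq A$. The image $T/A'$ is a subtorus, hence a direct factor, and has dimension $r+1$ or $r$.

In the first case $T/A\times\mathbf{G}_\chi\simeq T/A'$. Since $s+1>r+1$, the induction hypothesis gives \eqref{eq:obstr}. In the second case $T/A\times\mathbf{G}_\chi\simeq T/A'\times\Gm$, with trivial action on $\Gm$. As $M(\Gm)\simeq\un\oplus\un\vb{1}[-1]$, the module in \eqref{eq:obstr} is
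\[ h_{s+1}(Y\times T/A')_\fp\oplus h_s(Y\times T/A')_\fp. \]
This vanishes by the induction hypothesis, because $s>r=\dim(T/A')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanish}]
Let $J_0\subseteq\LL$ be the ideal of elements that kill $h_s(Y)$ for all admissible $h$ and all $s>0$. It is homogeneous. For each homogeneous $a\notin J_0$, choose an admissible theory $h^a$ and a homogeneous class $y_a\in h^a_s(Y)$ with $s>0$ and $ay_a\ne0$. Admissibility is preserved by twists and by the shift $[1-s]$. We may therefore arrange that $y_a\in\pi_1\Maps(M(Y),h^a)$.

The product $h=\prod_ah^a$ is admissible, and the annihilator of $y=(y_a)_a\in h_1(Y)$ is exactly $J_0$. By Lemma~\ref{lem:induct} with $A=T$, the class $y$ vanishes at every ordinary prime. So no ordinary prime contains $J_0$.

In particular $J_0\otimes\Q$ is the unit ideal, so $J_0$ contains an integer $m\ge1$. Every prime containing $J_0$ then contains $\prod_{p\mid m}\fs_p$. This ideal is finitely generated, so some power $J$ of it lies in $J_0$.
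\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmX:vanish}]
Theorem~\ref{thm:vanish} applies to $Y=\GL_n/G$ by Proposition~\ref{prop:homog}. The theory defined by $E$ is admissible by assumption, and $E_s(BG)$ is a direct summand of $E_s([Y/T])$.
\end{proof}

\section{Complex cobordism}\label{sec:mu}

In this section $k=\CC$. Betti realization is a symmetric monoidal colimit-preserving functor from motivic spectra to spectra, and it sends $\MGL$ to $\MU$. Let $\MU^{\mathrm{B}}$ be the image of $\MU$ under its right adjoint. This is an $\MGL$-algebra with $(\MU^{\mathrm{B}})^{a,b}(S)=\MU^a(S(\CC))$ for smooth varieties $S$.

Let $W$ be a smooth quasi-projective variety with linearized $G$-action, so that each $W\times^GU_\nu$ is a smooth variety. The union of the spaces $U_\nu(\CC)$ is contractible. Hence \ref{F:borel} gives
\begin{equation}\label{eq:betti}
(\MU^{\mathrm{B}})^{a,b}([W/G])\simeq\MU^a(W_{hG}),
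\end{equation}
where $W_{hG}$ is the topological Borel construction of $W(\CC)$.

Define $F\in\D(\CC)$ by the exact triangle $F\to\MGL\to\MU^{\mathrm{B}}$.

\begin{prop}\label{prop:fibre}
For every complex linear algebraic group $G$, the module $F_s(BG)$ is negligible for $s=0,-1,-2$.
\end{prop}
\begin{proof}
The $\LL$-module $\MU^{\mathrm{B}}_s(\CC)$ is free of rank one for even $s$ and zero for odd $s$. By \ref{F:conn} and Quillen's theorem on $\MU^*$, the map $\MGL_0(\CC)\to\MU^{\mathrm{B}}_0(\CC)$ is bijective, and $\MGL_s(\CC)=0$ for $s<0$. It follows that, in the range $s\le0$, the module $F_s(\CC)$ is free of rank one for $s=-3,-5,\dots$ and vanishes otherwise.

Let $E=\tau_{\le0}F$. By \eqref{eq:trunc}, all the modules $E_s(\CC)$ are free, and they vanish for $s>-3$. By Proposition~\ref{prop:diag}, $E_s(BA)=0$ for all diagonalizable $A$ and all $s>-3$. Theorem~\ref{thmX:vanish}, applied to $E[3]$, shows that $E_s(BG)$ is negligible for $s>-3$. Finally, $F_s(BG)\simeq E_s(BG)$ for $s\le0$, again by \eqref{eq:trunc}.
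\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmX:main}]
We have $\MGL_{-1}(BG)=0$ by Lemma~\ref{lem:conn}. The triangle defining $F$ therefore yields exact sequences
\begin{equation}\label{eq:les}
\begin{gathered}
F_0(BG)\to\MGL^{2*,*}(BG)\to\MU^{2*}(BG)\to F_{-1}(BG),\\
0\to\MU^{\odd}(BG)\to F_{-2}(BG).
\end{gathered}
\end{equation}
By Proposition~\ref{prop:fibre}, the map $\MGL^{2*,*}(BG)\to\MU^*(BG)$ has negligible kernel and cokernel. Landweber showed that $\MU^*(BG)$ is the inverse limit of the cobordism rings of the skeleta of $BG$ (see \cite{Lan2} or \cite[Lem.~2.2]{Tot1}), and hence also of the spaces $(U_\nu/G)(\CC)$. So this map factors through the surjection onto $\Omega^*(BG)$, as in \eqref{eq:comp}. Both factors then have negligible kernel and cokernel.

For the claim about torsion, let $H=\tau_{\le0}\MGL$. Then $H_s(\CC)$ is $\LL$ for $s=0$ and zero otherwise, and $H_0(BG)=\MGL_0(BG)$. By Proposition~\ref{prop:diag}, $H_*(BA)$ is torsion-free and concentrated in Chow degree zero for every diagonalizable $A$. Hence $H/m$ satisfies the hypothesis of Theorem~\ref{thmX:vanish} for every $m\ge1$. The $m$-torsion of $H_0(BG)$ is a quotient of $(H/m)_1(BG)$, so it is killed by an ideal $J$ which does not depend on $m$. This proves the claim for $\MGL^{2*,*}(BG)$. It follows for the other two rings, because a map with negligible kernel and cokernel restricts to such a map on torsion subgroups.
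\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmX:paved}]
Embed $X$ equivariantly as a closed subvariety of a $G$-stable open $W$ in the projective space of a representation. By Poincar\'e duality, the two Borel--Moore theories are, up to regrading, the $\MGL$-cohomology of $[W/G]$ with supports in $[X/G]$ and the relative cobordism $\MU^*(W_{hG},(W\smallsetminus X)_{hG})$. In view of \eqref{eq:betti}, the comparison map is induced by $\MGL\to\MU^{\mathrm{B}}$.

Let $\varnothing=X_0\subseteq\dots\subseteq X_m=X$ be a paving, with $X_i\smallsetminus X_{i-1}$ a vector bundle over $G/G_i$. This stratum is smooth and closed in $W\smallsetminus X_{i-1}$. For any $E\in\D(\CC)$, purity, the Thom isomorphism and homotopy invariance identify the cohomology supported on it in Chow degree $s$ with $E_s(BG_i)$.

Now use the long exact sequences of the filtration. By Proposition~\ref{prop:fibre}, the $F$-cohomology with supports in $[X/G]$ is negligible in Chow degrees $0$, $-1$ and $-2$. By Lemma~\ref{lem:conn}, the $\MGL$-cohomology with supports vanishes in Chow degree $-1$. We conclude by the analogue of \eqref{eq:les} with supports.
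\end{proof}

\section{Finite generation and K\"unneth formulas}\label{sec:fin}

We return to a general $k$. Let $Y=\GL_n/G$, and let $J$ be the ideal given by Theorem~\ref{thm:vanish}. All three parts of Theorem~\ref{thmX:fin} follow from one universal coefficient formula.

\begin{prop}\label{prop:uct}
Let $h$ be a theory with $h_s(\pt)=0$ for $s<0$. Then $J$ kills the kernel and cokernel of the composition map
\[ \mu_h:\MGL_0([Y/T])\otimes_Rh_0(\pt)\to h_0(Y). \]
\end{prop}
\begin{proof}
Let $q=\tau_{\le-1}h$. Then $q_s(\pt)=0$ for $s\ge0$ by definition, and for $s<0$ by the hypothesis and Lemma~\ref{lem:conn}. Each $T/A$ is a product of varieties $\mathbf{G}_\chi$, so \eqref{eq:gysin} gives $q_*(T/A)=0$. Thus every shift of $q$ is admissible, and $J\cdot q_*(Y)=0$. The map $\tau_{\ge0}h\to h$ is therefore bijective on $(-)_0(\pt)$, and $J$ kills its kernel and cokernel on $(-)_0(Y)$. It remains to show that $\mu_h$ is bijective for $h\in\Ind(\cC)_{\ge0}$.

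For such $h$, choose a direct sum $f$ of objects $\un\vb{b}$ and a map $f\to h$ which is surjective on $(-)_0(\pt)$. Its fibre $h'$ satisfies $h'_s(\pt)=0$ for $s<0$, and lies in the localizing subcategory generated by the $\un\vb{b}$. The truncation $\tau_{\le-1}h'$ lies in this subcategory too. It is also right orthogonal to it, by the first paragraph, so it vanishes. Thus $h'$ is connective.

By Lemma~\ref{lem:conn}, the sequence $h'_0\to f_0\to h_0\to0$ is exact both on $\pt$ and on $Y$. The map $\mu_f$ is bijective by compactness. Hence $\mu_h$ is surjective for every connective $h$. Applying this to $h'$, we see that $\mu_h$ is also injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmX:fin}]
(i) Set $Q=\MGL_0([Y/T])$. Let $h=\prod_y\un\vb{\deg y}$, where $y$ runs over the nonzero homogeneous elements of $Q$. Let $u\in h_0(Y)$ be the class whose component at $y$ is $y$. For each $a$ in a finite generating set of $J$, Proposition~\ref{prop:uct} expresses $au$ as a finite sum $\sum_j\mu_h(z_{a,j}\otimes w_{a,j})$. Projecting to the factor indexed by $y$ shows that $ay\in\sum_jRz_{a,j}$. Thus $JQ$ lies in a finitely generated $R$-submodule of $Q$, which is also finitely generated over $\Lambda$. By \eqref{eq:flag} and \ref{F:borel}, there are $\Lambda$-linear surjections $Q\to\MGL_0(BG)\to\Omega^*(BG)$. The claim follows.

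(ii) Take $h(P)=\Maps(P\otimes M(W),\un)$. It satisfies the hypothesis of Proposition~\ref{prop:uct} by Lemma~\ref{lem:conn}. Since $[(Y\times W)/\GL_n]\simeq[W/G]$, formula \eqref{eq:flag} identifies $\mu_h$ with the base change along $\Lambda\to R$ of the map in the statement. The latter is therefore a direct summand of $\mu_h$.

(iii) Take $h(P)=\Maps(P_{k'},\un)$, computed in $\D(BT_{k'})$. By \ref{F:conn}, $h_s(\pt)$ vanishes for $s<0$ and equals $R$ for $s=0$. So $\mu_h$ is the map given by extension of scalars, and we conclude as in (ii).
\end{proof}

\section{Height two}\label{sec:two}

We now prove Theorem~\ref{thmX:sharp}. In this section, classifying spaces and spectra are topological. Fix an odd prime $p$ and a Sylow $p$-subgroup $P\subseteq\GL_4(\mathbf{F}_p)$. Kriz and Lee proved that the Morava K-theory $K(2)^*(BP)$ has nonzero classes of odd degree \cite{Krz,KL}.

Let $\kappa$ be an algebraic closure of the fraction field of $\LL/\fs_p$. It carries a formal group law of height two. Let $E$ be the associated Lubin--Tate spectrum, so that $E^0=W(\kappa)[\![u_1]\!]$ is regular local of dimension two. We orient $E$ by a lift of the given coordinate. Then $\LL\to E^*$ is Landweber exact, and it sends homogeneous elements outside $\fs_p$ to units.

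\begin{lem}\label{lem:odd}
We have $E^{\odd}(BP^3)\ne0$.
\end{lem}
\begin{proof}
For every finite group $G$, the module $E^*(BG)$ is finitely generated over $E^*$ (see \cite{Rav} and \cite[\S\S 2, 8]{HS}). Hence the function spectrum $E^{BG}$ is a perfect $E$-module, and $E^{BG\times BG'}\simeq E^{BG}\otimes_EE^{BG'}$.

Suppose that $E^{\odd}(BP^3)=0$. The same then holds for the retracts $BP$ and $BP^2$. Set $Q_m=E^0(BP^m)$. For $m=1,2$, the K\"unneth spectral sequence for $BP^m\times BP$ has three columns and is concentrated in even internal degrees. It degenerates and gives
\[ \operatorname{Tor}_1^{E^0}(Q_m,Q_1)\simeq E^{-1}(BP^{m+1})=0. \]
By rigidity of Tor over regular local rings \cite{Lic}, $\operatorname{Tor}_2$ vanishes too. So $Q_3$ is the derived tensor cube of $Q_1$. Tensoring minimal resolutions, we find that
\[ 3\operatorname{pd}(Q_1)=\operatorname{pd}(Q_3)\le2. \]
Thus $Q_1$ is free, and the $E/(p,u_1)$-cohomology of $BP$ is even. But $E/(p,u_1)$ is a sum of even suspensions of $K(2)$. This contradicts the theorem of Kriz and Lee.
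\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmX:sharp}]
Let $X_\nu$ be the skeleta of a CW model of finite type for $BG$, and let $N_\nu^*$ be the image of $\MU^*(BG)$ in $\MU^*(X_\nu)$. By Landweber's theorem \cite[Lem.~2.2]{Tot1}, for every $\nu$ there is $\nu'\ge\nu$ such that the image of $\MU^*(X_{\nu'})$ in $\MU^*(X_\nu)$ equals $N^*_\nu$ in all degrees. Hence the tower
\[ E^*(X_\nu)=E^*\otimes_\LL\MU^*(X_\nu) \]
is pro-isomorphic to $\{E^*\otimes_\LL N_\nu^*\}_\nu$, whose transition maps are surjective. The Milnor sequence gives
\[ E^{\odd}(BG)\simeq\varprojlim_\nu E^*\otimes_\LL N_\nu^{\odd} \]
in each degree. If $\MU^{\odd}(BG)$ vanished at $\fs_p$, each of its homogeneous elements would be killed by a homogeneous element outside $\fs_p$. The right-hand side would then be zero, contradicting Lemma~\ref{lem:odd}.
\end{proof}

\begin{thebibliography}{BKWX}
\parskip 0pt

\bibitem[BKWX]{BKWX} T.~Bachmann, H.~J.~Kong, G.~Wang, Z.~Xu, \emph{The Chow t-structure on the $\infty$-category of motivic spectra}, Ann. of Math. \textbf{195} (2022).

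\bibitem[Des]{Des} D.~Deshpande, \emph{Algebraic cobordism of classifying spaces}, arXiv:0907.4437.

\bibitem[Duf]{Duf} J.~Duflot, \emph{Smooth toral actions}, Topology \textbf{22} (1983).

\bibitem[Fau]{Fau} H.~Fausk, \emph{Generalized Artin and Brauer induction for compact Lie groups}, arXiv:math/0609641.

\bibitem[HML]{HML} J.~Heller, J.~Malag\'on-L\'opez, \emph{Equivariant algebraic cobordism}, J. Reine Angew. Math. \textbf{684} (2013).

\bibitem[HKR]{HKR} M.~J.~Hopkins, N.~J.~Kuhn, D.~C.~Ravenel, \emph{Generalized group characters and complex oriented cohomology theories}, J. Amer. Math. Soc. \textbf{13} (2000).

\bibitem[HS]{HS} M.~Hovey, N.~P.~Strickland, \emph{Morava K-theories and localisation}, Mem. Amer. Math. Soc. \textbf{139} (1999).

\bibitem[Kha]{Kha} A.~A.~Khan, \emph{Lisse extensions of weaves}, preprint.

\bibitem[KR]{KR} A.~A.~Khan, C.~Ravi, \emph{Equivariant generalized cohomology via stacks}, arXiv preprint (2022), version of September 2025.

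\bibitem[Kri1]{Kri1} A.~Krishna, \emph{Equivariant cobordism of schemes}, Doc. Math. \textbf{17} (2012).

\bibitem[Kri2]{Kri2} A.~Krishna, \emph{The motivic cobordism for group actions}, arXiv:1206.5952.

\bibitem[Krz]{Krz} I.~Kriz, \emph{Morava K-theory of classifying spaces: some calculations}, Topology \textbf{36} (1997).

\bibitem[KL]{KL} I.~Kriz, K.~P.~Lee, \emph{Odd-degree elements in the Morava $K(n)$ cohomology of finite groups}, Topology Appl. \textbf{103} (2000).

\bibitem[Lan1]{Lan1} P.~S.~Landweber, \emph{Coherence, flatness and cobordism of classifying spaces}, Proc. Adv. Study Inst. on Algebraic Topology (Aarhus, 1970).

\bibitem[Lan2]{Lan2} P.~S.~Landweber, \emph{Elements of infinite filtration in complex cobordism}, Math. Scand. \textbf{30} (1972).

\bibitem[Lev]{Lev} M.~Levine, \emph{Comparison of cobordism theories}, J. Algebra \textbf{322} (2009).

\bibitem[LM]{LM} M.~Levine, F.~Morel, \emph{Algebraic cobordism}, Springer (2007).

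\bibitem[Lic]{Lic} S.~Lichtenbaum, \emph{On the vanishing of Tor in regular local rings}, Illinois J. Math. \textbf{10} (1966).

\bibitem[Lur]{Lur} J.~Lurie, \emph{Higher algebra} (2017).

\bibitem[Mer]{Mer} A.~S.~Merkurjev, \emph{Comparison of the equivariant and the standard K-theory of algebraic varieties}, St. Petersburg Math. J. \textbf{9} (1998).

\bibitem[NS\O]{NSO} N.~Naumann, M.~Spitzweck, P.~A.~{\O}stv{\ae}r, \emph{Motivic Landweber exactness}, Doc. Math. \textbf{14} (2009).

\bibitem[Qui]{Qui} D.~Quillen, \emph{The spectrum of an equivariant cohomology ring I}, Ann. of Math. \textbf{94} (1971).

\bibitem[Rav]{Rav} D.~C.~Ravenel, \emph{Morava K-theories and finite groups}, Contemp. Math. \textbf{12} (1982).

\bibitem[Rio]{Rio} J.~Riou, \emph{Dualit\'e de Spanier--Whitehead en g\'eom\'etrie alg\'ebrique}, C. R. Math. Acad. Sci. Paris \textbf{340} (2005).

\bibitem[S\O]{SO} M.~Spitzweck, P.~A.~{\O}stv{\ae}r, \emph{The Bott inverted infinite projective space is homotopy algebraic K-theory}, Bull. Lond. Math. Soc. \textbf{41} (2009).

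\bibitem[Sta]{Sta} N.~Stapleton, \emph{Transchromatic generalized character maps}, Algebr. Geom. Topol. \textbf{13} (2013).

\bibitem[Sum]{Sum} H.~Sumihiro, \emph{Equivariant completion}, J. Math. Kyoto Univ. \textbf{14} (1974).

\bibitem[Tho1]{Tho1} R.~W.~Thomason, \emph{Algebraic K-theory of group scheme actions}, Ann. of Math. Stud. \textbf{113} (1987).

\bibitem[Tho2]{Tho2} R.~W.~Thomason, \emph{Une formule de Lefschetz en K-th\'eorie \'equivariante alg\'ebrique}, Duke Math. J. \textbf{68} (1992).

\bibitem[Tot1]{Tot1} B.~Totaro, \emph{The Chow ring of a classifying space}, Proc. Sympos. Pure Math. \textbf{67} (1999).

\bibitem[Tot2]{Tot2} B.~Totaro, \emph{Group cohomology and algebraic cycles}, Cambridge Univ. Press (2014).

\bibitem[Tot3]{Tot3} B.~Totaro, \emph{The motive of a classifying space}, Geom. Topol. \textbf{20} (2016).

\bibitem[Yag]{Yag} N.~Yagita, \emph{Applications of Atiyah--Hirzebruch spectral sequences for motivic cobordism}, Proc. London Math. Soc. \textbf{90} (2005).

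\end{thebibliography}

\end{document}
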